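\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title[The stochastic heat flow from time-correlated potentials]
{Convergence of the planar heat equation with a time-correlated
potential to the critical stochastic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
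\begin{abstract}
We consider the heat equation on $\R^2$ with a weak multiplicative
potential, given by a stationary space-time random field with a finite
range of dependence, an exponential moment and positive integrated
covariance. The field may be correlated in time and non-Gaussian, and its
covariance may change sign. We determine the critical window of the
coupling constant explicitly. In this window, after a deterministic
normalization and in a moving frame, the rescaled fundamental solution
converges in law, as a continuous measure-valued process, to the critical
two-dimensional stochastic heat flow. All moments converge as well.

\smallskip
A particular case is a Wong-Zakai theorem for the critical planar
stochastic heat equation, with noise mollified in both space and time.
Earlier convergence theorems for this flow require independence in time.
The proof rests on a renewal expansion of the Feynman-Kac weights, which
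separates the self-interaction of each path from the mutual interactions.
\end{abstract}
\maketitle

\part{Introduction and main results}

\section{Introduction}

\subsection{Planar polymers and disorder with memory}

Dimension two is critical for the multiplicative stochastic heat
equation. If the noise is regularized at scale $N^{-1/2}$, the
fluctuations of the solution undergo a transition when the squared
coupling constant crosses $4\pi/\log N$ \cite{BC,CSZ17}. In a window of
width $(\log N)^{-2}$ around this value there is a non-Gaussian limit,
the critical stochastic heat flow $\mathrm{SHF}(\theta)$. Caravenna, Sun
and Zygouras \cite{CSZ} constructed it from lattice polymers, and Tsai
\cite{Tsai} characterized it by a list of axioms.

This flow is expected to be universal. However, the models known to
converge to it are independent in time, whereas a potential that is a
genuine function of time has some memory. In dimension one, the
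Wong-Zakai theorem of Hairer and Pardoux \cite{HP} and the central limit
theorem of Hairer and Shen \cite{HS} show that a short memory affects only
the renormalization. To our knowledge, the corresponding statement in the
critical window of dimension two has remained open, even for mollified
Gaussian white noise. We prove it here.

\subsection{The model and the main result}

Let $V$ be a centered stationary field on $\R\times\R^2$ with a finite
range of dependence, whose covariance has integral one. Consider
\begin{equation}\label{eq:pde}
 \partial_tu=\tfrac12\Delta u+\beta Vu .
\end{equation}
We divide the fundamental solution by its mean exponential growth
$e^{\lambda_\beta t}$, follow it at its mean velocity $v_\beta$, and
rescale time by $N$ and space by $\sqrt N$. Call the result $Z^N$.
Theorem~\ref{thm:main} states that
\begin{equation}\label{eq:window}
 \log N-\frac{4\pi}{\beta_N^2}+\frac{4\pi c_{21}}{\beta_N}+\theta_V
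 \longrightarrow\theta
\end{equation}
implies the convergence in law of $Z^N$ to $\mathrm{SHF}(\theta)$. The
constants $c_{21}$ and $\theta_V$ are explicit integrals of the cumulants
of $V$ of order at most four.

The memory is visible in $\theta_V$. A path interacts with its own recent
past, and this changes its diffusivity by a term of order $\beta^2$. The
change vanishes in the limit, but it has the same order as the relative
width of the critical window. It therefore shifts $\theta$ by a finite
amount.

\subsection{Related work}

For noise that is white in time, Gu, Quastel and Tsai \cite{GQT} proved
the convergence of all moments, building on \cite{DFT,DR}. Convergence of
the process is proved in \cite{Tsai}. Surendranath \cite{Sur} treats
continuous-time lattice polymers. The widest universality theorem we know
is that of Drillick, Hou and Parekh \cite{DHP}. It gives convergence of
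finite-dimensional distributions for a large class of spatially
correlated linear flows with independent time increments. Its proof uses
a Markov representation of the moments, which \eqref{eq:pde} does not
have.

For Gaussian potentials with memory, Edwards-Wilkinson fluctuations were
obtained by Gu, Ryzhik and Zeitouni \cite{GRZ} in dimension at least
three, and by Kotitsas \cite{Kot} in dimension two below the critical
coupling. The latter is the closest earlier result on \eqref{eq:pde}. In
dimension one, Gu and Tsai \cite{GT} gave a Feynman-Kac proof of the
Wong-Zakai theorem.

\subsection{Strategy of the proof}

We start from the scheme that Deya \cite{Deya} uses for the fractional
parabolic Anderson model on the line. One subtracts a single deterministic
growth rate, common to all paths. What then distinguishes the model from a
Wick-ordered one is the centered self-intersection of the path. A one-path
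computation controls this term, a two-path computation controls the mutual
intersection, and increment bounds give functional convergence.

In \cite{Deya} the centered self-intersection has uniformly bounded
exponential moments. Here its variance is typically of order $\beta^4N$,
which diverges, so it has to be resummed. We write the weight of each unit
time interval as $1+\chi$ and expand the product. Wherever the term $1$ is
selected, the past and the future become independent. The generating
function of the $n$th moment thus takes the form $(1-W(z))^{-1}$, with
$W(z)$ a small perturbation of one free step. Expansions of this kind are
classical for sums of $m$-dependent variables; compare \cite{Hei}.

The one-path problem then yields $\lambda_\beta$, $v_\beta$ and the
diffusivity. The two-path problem yields one scalar, the effective
coupling, which we compute up to order $\beta^4$ from the variance of the
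solution. Interactions involving two different pairs at once are
negligible. Pair interactions are summed by the resolvent method of
\cite{DFT,DR,GQT}. Our expansion has terms of both signs, so we return to
the time variable by a contour integral, as is done for Ritt operators
\cite{NZ}. Tsai's axioms identify the limit.

\subsection{Organization of the paper}

The statements are in Section~\ref{sec:results}. The expansion is derived
in Section~\ref{sec:renewal} and applied to one, two and $n$ paths in
Sections~\ref{sec:one}, \ref{sec:two} and~\ref{sec:n}.
Section~\ref{sec:incr} proves tightness, and Section~\ref{sec:end}
identifies the limit.

\section{Setting and main results}\label{sec:results}

\subsection{The potential and the normalized flow}

Throughout, $V$ is a measurable, centered, real random field on
$\R\times\R^2$, stationary under all translations, such that:
\begin{itemize}
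\item[(A1)] $\E[e^{c|V(0,0)|}]<\infty$ for some $c>0$;
\item[(A2)] the restrictions of $V$ to two sets at distance at least $1$
are independent;
\item[(A3)] the covariance $R(t,x)=\E[V(0,0)V(t,x)]$ has integral $1$.
\end{itemize}
Any finite range and any positive integral reduce to this case, by a
parabolic change of scale and a change of $\beta$. We write $\E$ for
expectation over $V$, $E$ for expectation over Brownian paths, and
$p_t(x)=(2\pi t)^{-1}e^{-|x|^2/2t}$. Kernels are identified with the
measures and operators they define. The norm of $L^p(\Omega)$ is
$\|\cdot\|_p$, while $\|\cdot\|$ is a spatial $L^2$ norm or an operator
norm. The pairing $\ip fg=\int fg$ is bilinear.

The Feynman-Kac fundamental solution of \eqref{eq:pde} is
\[
 \mathsf Z_{s,t}(x,y)=p_{t-s}(y-x)\,
 E\Bigl[e^{\beta\int_s^tV(r,B_r)\dd r}\Bigm|B_s=x,\ B_t=y\Bigr].
\]
Put $m(t,\xi)=\int\E[\mathsf Z_{0,t}(0,y)]e^{i\xi\cdot y}\dd y$. For small
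$\beta$, Proposition~\ref{prop:one} shows that the limits along the
integers
\begin{equation}\label{eq:lambda}
 \lambda=\lambda_\beta=\lim_{k\to\infty}\frac{\log m(k,0)}k,\qquad
 v=v_\beta=\lim_{k\to\infty}\frac{\nabla_\xi m(k,0)}{ik\,m(k,0)}
\end{equation}
exist. We define
\begin{equation}\label{eq:Z}
 Z_{s,t}(x,y)=e^{-\lambda(t-s)}\mathsf Z_{s,t}(x+sv,y+tv),\qquad
 Z^N_{s,t}(x,y)=NZ_{Ns,Nt}(\sqrt Nx,\sqrt Ny),
\end{equation}
with $Z^N_{t,t}$ the identity. Let $\mathcal C$ be the space of continuous
maps from $\{(s,t)\in\R^2:s\le t\}$ to the locally finite positive
measures on $\R^4$. Measures carry the vague topology, and $\mathcal C$
the topology of locally uniform convergence. For small $\beta$, one has
$Z^N\in\mathcal C$ almost surely. This follows by dominated convergence,
since (A1)-(A2) make $\exp(\beta\int_I|V(r,B_r)|\dd r)$ integrable for
bounded $I$.

\subsection{The stochastic heat flow}\label{sub:shf}

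For a pair $\alpha=\{i<j\}\subset\{1,\dots,n\}$, we use on $\R^{2n}$ the
coordinates
\[
 r=x_\alpha:=x_i-x_j,\qquad
 y=\bigl(\tfrac12(x_i+x_j),(x_k)_{k\notin\alpha}\bigr).
\]
The dual coordinates are $q=\frac12(\xi_i-\xi_j)$ and
$\eta=(\xi_i+\xi_j,(\xi_k)_{k\notin\alpha})$. A quadratic form $e$ is
defined by $\frac12|\xi|^2=|q|^2+e(\eta)$. Let $S_\alpha$ be the
restriction to $\{r=0\}$, let $\cR_0=(\zeta-\frac12\Delta)^{-1}$, and let
$J$ be the Fourier multiplier in $y$ with symbol
\[
 J(\zeta,\eta)=\frac{4\pi}{\log(\zeta+e(\eta))-\theta}.
\]
We use two results from the literature.

\begin{theorem}[{\cite[Sections~1 and~8]{GQT}}]\label{thm:GQT}
For $n\ge2$ and $\theta\in\R$, there is a self-adjoint operator
$H_n^\theta$ on $L^2(\R^{2n})$, bounded below, whose resolvent
$\cR(\zeta)=(\zeta+H_n^\theta)^{-1}$ is given, for
$\operatorname{Re}\zeta$ large, by the norm convergent series
\begin{equation}\label{eq:GQT}
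 \cR_0+\sum_{k\ge1}\ \sum_{\alpha_1\ne\cdots\ne\alpha_k}
 (\cR_0S_{\alpha_1}^*)J(S_{\alpha_1}\cR_0S_{\alpha_2}^*)J\cdots
 J(S_{\alpha_k}\cR_0).
\end{equation}
Only consecutive indices are required to differ. The delta-Bose semigroup
$Q_n(t)=e^{-tH_n^\theta}$ has a nonnegative kernel.
\end{theorem}

We also put $Q_1(t)=e^{t\Delta/2}$.

\begin{theorem}[{\cite[Theorem~1.3 and Proposition~1.5]{Tsai}}]
\label{thm:Tsai}
Let $\cZ$ be a random element of $\mathcal C$ with the following
properties.
\begin{enumerate}
\item For $t_0<\dots<t_k$, the measures $\cZ_{t_{j-1},t_j}$ are
independent.
\item For $n\le4$ and $s<t$, one has $\E[\cZ_{s,t}^{\otimes n}]=Q_n(t-s)$.
\item For $s<t<u$, there are nonnegative $\rho_\ell\in C_c(\R^2)$, whose
convolution operators tend strongly to the identity of $L^2$, such that
the measures
$\int_{y,y'}\cZ_{s,t}(\mathrm dx,\mathrm dy)\rho_\ell(y-y')
\cZ_{t,u}(\mathrm dy',\mathrm dx')$
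are locally finite and converge vaguely in probability to $\cZ_{s,u}$.
\end{enumerate}
Then the law of $\cZ$ is uniquely determined. It is $\mathrm{SHF}(\theta)$.
\end{theorem}

\subsection{Convergence in the critical window}

Let $B,B'$ be independent two-sided planar Brownian motions vanishing at
time $0$. With $s_1=t_1=0$ and $\operatorname{cum}$ the joint cumulant
over $V$, set, for $j,l\ge1$,
\[
 c_{jl}=E\int\operatorname{cum}\Bigl(\bigl(V(s_i,B_{s_i})\bigr)_{i\le j},
 \bigl(V(t+t_i,x+B'_{t_i})\bigr)_{i\le l}\Bigr)
 \dd s_2\cdots\mathrm ds_j\dd t_2\cdots\mathrm dt_l\dd t\dd x .
\]
The integrand is bounded. By (A2), it vanishes unless all its points lie
within distance $j+l$ of the origin. One has $c_{jl}=c_{lj}$ and
$c_{11}=1$. Next, set
\begin{align*}
 \mathcal G(t,x)&=|t|\,p_{|t|}(x)+\int_0^\infty\Bigl(
 \mathbf 1_{\{\varrho>|t|\}}p_\varrho(x)
 -\frac{\mathbf 1_{\{\varrho>1\}}}{2\pi\varrho}\Bigr)\dd\varrho,\\
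 \mathfrak e&=\int_{\R^6}R(t,x)\,\mathcal G(t-t',x-x')\,R(t',x')
 \dd t\dd x\dd t'\dd x',\\
 \mathfrak d&=\int_0^\infty\!\!\int_{\R^2}R(t,x)\,(|x|^2-2t)\,p_t(x)\dd x\dd t .
\end{align*}
With $\gamma$ the Euler constant, the shift in \eqref{eq:window} is
\begin{equation}\label{eq:thetaV}
 \theta_V=\log2-\gamma+2\pi(\mathfrak e-\mathfrak d)
 +4\pi\Bigl(\frac{c_{31}}3+\frac{c_{22}}4-c_{21}^2\Bigr).
\end{equation}

\begin{theorem}[Convergence of the flow]\label{thm:main}
Assume \textup{(A1)-(A3)}. Let $N\to\infty$ along a sequence of real
numbers, and let $\beta=\beta_N>0$ tend to $0$ in such a way that
\eqref{eq:window} holds with $\theta\in\R$. Then $Z^N$ converges in law in
$\mathcal C$ to $\mathrm{SHF}(\theta)$.
\end{theorem}

\begin{theorem}[Convergence of the moments]\label{thm:moments}
Under the same assumptions, put $M_n^N(t)=\E[(Z^N_{0,t})^{\otimes n}]$.
For every $n\ge1$ and $T>0$,
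\begin{equation}\label{eq:unif}
 \limsup_{N\to\infty}\ \sup_{0\le t\le T}\|M^N_n(t)\|<\infty .
\end{equation}
Moreover, $M_n^N(t_N)\to Q_n(t)$ strongly on $L^2(\R^{2n})$ whenever
$t_N\to t>0$.
\end{theorem}

\begin{corollary}[Wong-Zakai theorem]
Let $\dot W$ be a space-time white noise on $\R\times\R^2$. Let $\rho$ be
smooth, even in $x$, of integral one and supported in the centered ball of
radius $\frac12$. Put
$\rho_\varepsilon(t,x)=\varepsilon^{-4}\rho(t/\varepsilon^2,x/\varepsilon)$,
and compute $\mathfrak e,\mathfrak d,\lambda_\beta$ for $V=\rho*\dot W$. If
\[
 \beta_\varepsilon^2=\frac{2\pi}{|\log\varepsilon|}
 +\frac{\pi\bigl(\theta-\log2+\gamma-2\pi(\mathfrak e-\mathfrak d)\bigr)}
 {|\log\varepsilon|^2},
\]
then the fundamental solution of
$\partial_tu=\frac12\Delta u+(\beta_\varepsilon\,\rho_\varepsilon*\dot W
-\varepsilon^{-2}\lambda_{\beta_\varepsilon})u$ converges in law in
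$\mathcal C$ to $\mathrm{SHF}(\theta)$ as $\varepsilon\downarrow0$.
\end{corollary}

\begin{proof}
Take $N=\varepsilon^{-2}$. The field $NV(Nt,\sqrt Nx)$ has the law of
$\rho_\varepsilon*\dot W$, the higher cumulants vanish, and $v=0$ by
symmetry.
\end{proof}

\subsection{Comments and open questions}

\begin{remark}[The case without memory]
Formally take $R(t,x)=\delta_0(t)\Phi(x)$ and $V$ Gaussian. Then
$\mathfrak d=0$ and $2\pi\mathcal G(0,x)=\log2-\gamma-2\log|x|$, so that
$\theta_V=2\log2-2\gamma-2\iint\Phi(x)\Phi(x')\log|x-x'|$. This is the
tuning of \cite{GQT,Tsai}.
\end{remark}

\begin{remark}[Scope]
Exact independence at a finite distance is used throughout. We do not
treat potentials that are only mixing, and we obtain no rate of
convergence. The counterterm $\lambda_\beta$ is a convergent power series
in $\beta$. Since $N$ is exponentially large in $\beta^{-2}$, this series
cannot be truncated unless it terminates.
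\end{remark}

\part{Proofs}

Constants may depend on the law of $V$, on the number $n$ of paths and on
fixed exponents, but not on $\beta$, $N$ or the paths. The parameter
$|\beta|$ is always small, depending on the same data. It is sometimes
allowed to be complex, and we say so when it is.

\section{A renewal expansion of the moments}\label{sec:renewal}

\subsection{Estimates along fixed paths}

Fix continuous paths $b^1,\dots,b^n$, and put
\[
 X_{s,t}=\sum_{i=1}^n\int_s^tV^i(r,b^i_r)\dd r,\qquad
 \chi_k=e^{\beta X_{k-1,k}}-1 .
\]
We consider three systems. In the original one, every $V^i$ equals $V$. In
the system marked by a superscript $0$, the $V^i$ are independent copies of
$V$. In the system marked by a pair $\alpha$, the two paths of $\alpha$
share one copy and each other path has its own. This subsection applies to
all three.

By Jensen's inequality and (A1), the variable $X_{s,t}/(t-s)$ has a
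uniformly bounded exponential moment. Hence, for complex $\beta$ and
$t-s\le2$,
\begin{equation}\label{eq:basic}
 \|e^{\beta X_{s,t}}-1\|_p\le C|\beta|(t-s),\qquad
 |\E\chi_1|\le C|\beta|^2,\qquad
 \|\chi_1\cdots\chi_\ell\|_p\le(C|\beta|)^\ell .
\end{equation}
For the last bound, separate even from odd indices by the Cauchy-Schwarz
inequality, and use (A2) within each class. We shall combine
\eqref{eq:basic} with the identity
\begin{equation}\label{eq:first}
 \prod_{k=1}^L(1+\chi_k)=\sum_{\ell=0}^{L-1}\chi_1\cdots\chi_\ell
 \prod_{k=\ell+2}^L(1+\chi_k)+\chi_1\cdots\chi_L,
\end{equation}
which sorts the terms by the first index at which $1$ is selected. In each
summand, the two products are independent.

\begin{lemma}[Cutting a path]\label{lem:cut}
Let $\beta>0$ and $s\le s'\le t\le u$. If $\Theta$ depends only on the
potential at times in $[s',t]$, then
\[
 \E\bigl[e^{\beta X_{s,s'}}\,|\Theta|\,e^{\beta X_{t,u}}\bigr]
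 \le C\|\Theta\|_2\,\E[e^{\beta X_{s,s'}}]\,\E[e^{\beta X_{t,u}}].
\]
\end{lemma}

\begin{proof}
Set $X_{r,u}=0$ for $r\ge u$, and $F(r)=\E[e^{\beta X_{r,u}}]$. Apply
\eqref{eq:first} to the $L=\lfloor u-t\rfloor$ unit intervals starting at
$t$, and attach the remaining fraction to the last term. This gives
\begin{equation}\label{eq:right}
 e^{\beta X_{t,u}}=\sum_{\ell=0}^LH_\ell\,e^{\beta X_{t+\ell+1,u}},
 \qquad\|H_\ell\|_4\le C(C\beta)^\ell .
\end{equation}
If $L=0$, then $F(t)=1+O(\beta)$. If $L\ge1$, then $H_0=1$, so that
\[
 |F(t)-F(t+1)|\le C\sum_{\ell\ge1}(C\beta)^\ell F(t+\ell+1).
\]
Induction on $L$ gives $F(t+1)\le2F(t)$ for all $t$. Hence
$F(t+\ell+1)\le2^{\ell+1}F(t)$.

Expand $e^{\beta X_{s,s'}}$ in the same way, backwards from $s'$, with
coefficients $H'_{\ell'}$. In the product of the two expansions, the two
outer exponentials and $H'_{\ell'}|\Theta|H_\ell$ are independent. The
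claim follows from H\"older's inequality and the convergence of
$\sum_{\ell,\ell'}(2C\beta)^{\ell+\ell'}$.
\end{proof}

\subsection{The renewal equation}

In this subsection, $\beta$ may be complex, and $\lambda\in\mathbb C$ and
$v\in\R^2$ in \eqref{eq:Z} are arbitrary parameters of modulus at most
one. Let $\Pi_t(x,y)=e^{-\lambda t}p_t(y+tv-x)$ be the kernel without
potential. The same symbol denotes its tensor powers, and $\Pi=\Pi_1$. Put
\[
 M(t)=\E[Z_{0,t}^{\otimes n}],\qquad U(0)=1,\qquad
 U(k)=M(k-1)\Pi\quad(k\ge1).
\]
With $B$ a Brownian motion in $\R^{2n}$ started at $x$, and with $v$
acting on each component, define
\[
 W_\ell(x,y)=e^{-n\lambda\ell}
 E_x\bigl[\E[\chi_1\cdots\chi_\ell]\,\Pi(B_\ell-\ell v,y)\bigr],\qquad
 W(z)=\sum_{\ell\ge0}z^{\ell+1}W_\ell .
\]
Identity \eqref{eq:first}, stationarity and the Markov property of $B$
give $U(k)=\sum_{\ell<k}W_\ell\,U(k-1-\ell)$. Thus, for small $|z|$,
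\begin{equation}\label{eq:renewal}
 G(z):=\sum_{k\ge0}z^kU(k)=(1-W(z))^{-1}.
\end{equation}
The same formulas hold with superscripts $0$ and $\alpha$. For real
parameters, Lemma~\ref{lem:cut} with
$\Theta=e^{\beta X_{(k-1)_+,t}}-1$ gives the inequality of kernels
\begin{equation}\label{eq:MU}
 |M(t)-U(k)\Pi_{t-k}|\le C\beta\,U(k)\Pi_{t-k},\qquad k=\lfloor t\rfloor .
\end{equation}

We separate the mutual interactions by writing
\[
 D_\alpha=W^\alpha-W^0,\qquad D_*=W-W^0-\sum_\alpha D_\alpha .
\]
Put $w(r)=e^{-|r|}$, $w_\alpha(x)=w(x_\alpha)$ and
$w_*=\sum_{\alpha\ne\alpha'}w_\alpha w_{\alpha'}$. The letter $\iota$
stands for a pair or for $*$. When $n=2$, one has $D_*=0$ and the index
$*$ is omitted.

\begin{lemma}[Kernel bounds]\label{lem:kernels}
For $|z|\le2$, one has $D_\iota=w_\iota\widetilde D_\iota w_\iota$, and
\[
 |(W^0(z)-z\Pi)(x,y)|+|\widetilde D_\iota(z)(x,y)|
 \le C|\beta|^2e^{-2|x-y|}.
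\]
These kernels are analytic in $(\beta,\lambda,z)$.
\end{lemma}

\begin{proof}
In all systems $W_0=\Pi$. For $\ell\ge1$, \eqref{eq:basic} gives
$|\E[\chi_1\cdots\chi_\ell]|\le(C|\beta|)^{\ell\vee2}$.

Call $\{i,j\}$ an edge if $B^i([0,\ell])$ and $B^j([0,\ell])$ are at
distance less than $1$. By (A2), the integrand defining $D_\alpha$
vanishes unless $\alpha$ is an edge. If there is no edge, all systems give
the same value of $\E[\chi_1\cdots\chi_\ell]$. If $\alpha$ is the only
edge, the original system gives the same value as the system $\alpha$. The
integrand defining $D_*$ therefore vanishes unless there are at least two
edges.

Let $B^*=\max_{s\le\ell}|B_s-x|$. If $\alpha$ is an edge, then
$|x_\alpha|\le1+2B^*$, so that $1\le e^{2+4B^*}w_\alpha(x)^2$. Moreover,
\[
 |\Pi(B_\ell-\ell v,y)|\le C^{\ell+1}e^{6B^*}e^{-6|x-y|},\qquad
 E_x[e^{14B^*}]\le C^{\ell+1}.
\]
Summing over $\ell\ge1$ proves the bound on $W^0$, and gives
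$|D_\iota(x,y)|\le C|\beta|^2w_\iota(x)^2e^{-6|x-y|}$. It remains to use
$w_\iota(x)\le e^{4|x-y|}w_\iota(y)$. The series converge uniformly, which
gives analyticity.
\end{proof}

\section{The one-path problem}\label{sec:one}

The symbol of a translation invariant kernel $A$ is
$A(\xi)=\int A(0,y)e^{i\xi\cdot y}\dd y$.

\subsection{Growth rate, velocity and diffusivity}

\begin{proposition}\label{prop:one}
For complex $\beta$ and $\xi\in\mathbb C^2$ with $|\xi|\le\frac12$,
\begin{equation}\label{eq:m}
 m(k,\xi)=H(\xi)e^{k\psi(\xi)}+O\bigl(|\beta|^2(\tfrac23)^k\bigr).
\end{equation}
Here $H=1+O(\beta^2)$ and $\psi=-\frac12\xi\cdot\xi+O(\beta^2)$ are
analytic in $(\beta,\xi)$. In particular, the limits \eqref{eq:lambda}
exist, and
\[
 \psi(\xi)=\lambda+iv\cdot\xi-\tfrac12\,\xi\cdot a\xi+O(|\xi|^3)
\]
for a symmetric matrix $a$. The quantities $\lambda$, $v$ and $a-I$ are
$O(\beta^2)$, they are real for real $\beta$, and
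\begin{equation}\label{eq:det}
 \sqrt{\det a}=1+\tfrac12\mathfrak d\,\beta^2+O(\beta^3).
\end{equation}
\end{proposition}

\begin{proof}
Use \eqref{eq:renewal} with $n=1$ and with both parameters $\lambda,v$ set
to zero. Then $U(k+1,\xi)=m(k,\xi)e^{-\xi\cdot\xi/2}$, and
$W(z,\xi)=ze^{-\xi\cdot\xi/2}+O(\beta^2)$ by Lemma~\ref{lem:kernels}. By
Rouch\'e's theorem, $1-W(\cdot,\xi)$ has exactly one zero in
$|z|\le\frac32$. It is simple, and we call it $e^{-\psi(\xi)}$.

Move the contour in Cauchy's formula for $U(k+1,\xi)$ to $|z|=\frac32$.
The residue is the first term of \eqref{eq:m}. The remaining integral
vanishes at $\beta=0$, and its integrand differs from the one at $\beta=0$
by $O(|\beta|^2(\frac23)^k)$. This proves \eqref{eq:m}. For real $\beta$
and $\vartheta\in\R^2$, one has $m(k,-i\vartheta)>0$, so
$\psi(-i\vartheta)$ is real.

Let $\psi_2$ be the coefficient of $\beta^2$ in $\psi$. By \eqref{eq:m},
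the coefficient of $\beta^2$ in $m(k,\xi)e^{k|\xi|^2/2}$ is
$k\psi_2(\xi)+O(1)$ for real $\xi$. Expanding the Feynman-Kac exponential
to second order, we obtain
\[
 \psi_2(\xi)=\int_0^\infty\!\!\int_{\R^2}
 R(t,x)\,e^{t|\xi|^2/2+i\xi\cdot x}p_t(x)\dd x\dd t .
\]
Thus
$\operatorname{tr}a=-\Delta\psi(0)=2+\mathfrak d\beta^2+O(\beta^3)$, which
gives \eqref{eq:det}.
\end{proof}

From now on, $\lambda$ and $v$ are given by \eqref{eq:lambda}, with one
exception. For nonreal $\beta$ we put $v=0$ and consider only momenta with
$\sum_i\xi_i=0$. On these momenta, none of our operators depends on $v$.

\begin{lemma}[Independent paths]\label{lem:free}
There is $\mu=1+O(\beta^2)$, analytic in $\beta$, such that
$U^0(k,0)=\mu+O((\frac45)^k)$. For $|z|\le1$ and real $\xi$, put
$d=|1-z|+|\xi|^2$. Then
\begin{gather}
 1-W^0(z,\xi)=\mu^{-1}\Bigl(1-z+\tfrac12\sum_i\xi_i\cdot a\xi_i\Bigr)
 +O(d^{3/2}),\label{eq:taylor}\\
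 |1-W^0(z,\xi)|\ge c\,(d\wedge1),\qquad |G^0(z,\xi)-1|\le C/d .
 \label{eq:G0}
\end{gather}
\end{lemma}

\begin{proof}
The operator $U^0(k)$ is the tensor power of its one-path version. By
\eqref{eq:m}, for $\xi$ near $0$,
\[
 U^0(k,\xi)=\mu(\xi)e^{k\Psi(\xi)}+O((\tfrac45)^k),\qquad
 \Psi(\xi)=-\tfrac12\sum_i\xi_i\cdot a\xi_i+O(|\xi|^3),
\]
with $\mu(\xi)=1+O(\beta^2)$. Set $\mu=\mu(0)$. By \eqref{eq:renewal}, the
bounded analytic function $1-W^0$ vanishes at $z=e^{-\Psi(\xi)}$, and its
$z$-derivative at $(1,0)$ is $-1/\mu$. Taylor's formula gives
\eqref{eq:taylor} for small $d$. For other $d$ it is trivial.

Since $\operatorname{Re}(1-z)\ge0$, \eqref{eq:taylor} gives the lower
bound in \eqref{eq:G0} when $d$ is below some constant $d_0$. For
$d\ge d_0$, use $W^0=ze^{-|\xi|^2/2}+O(\beta^2)$, which holds uniformly in
real $\xi$. Finally, each $W_\ell$ ends with the factor $\Pi$, so
$|W^0(z,\xi)|\le Ce^{-|\xi|^2/2}$. The last bound follows from
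$G^0-1=W^0/(1-W^0)$.
\end{proof}

\subsection{The averaged path measure}

Let $\beta>0$ and $n=1$. Let $\widehat P_t$ be the measure with density
$e^{-\lambda t}\E[e^{\beta X_{0,t}}]$ with respect to the law of $B$
started at $0$. Denote its mass by $\bar m(t)$, and put $b_s=B_s-sv$.

\begin{lemma}\label{lem:annealed}
For every $p>2$ and $t,r>0$,
\[
 \widehat P_t\Bigl(\sup_{s\le t}|b_s|>r\Bigr)\le C_p(\sqrt t/r)^p .
\]
Moreover, $\bar m(t)=\bar m_\infty+O((\frac45)^t)$ for all real $t\ge0$,
with $\bar m_\infty=1+O(\beta)$.
\end{lemma}

\begin{proof}
Cut at time $\lfloor t\rfloor$ by Lemma~\ref{lem:cut} and use
\eqref{eq:m}. This gives
$\widehat E_t[e^{\vartheta\cdot b_t}]\le Ce^{Ct|\vartheta|^2}$ for real
$|\vartheta|\le\frac14$. Hence $\bar m\le C$, and
$\widehat E_t|b_t|^p\le C_pt^{p/2}$ for $t\ge1$. The latter bound also
holds for $t\le1$, where the density is bounded. Cutting at $s$ and $s'$
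now gives $\widehat E_t|b_{s'}-b_s|^p\le C_p|s'-s|^{p/2}$. Kolmogorov's
inequality proves the first claim.

For $r,r'\in[0,1]$, divide $[0,r+k+r']$ into an interval of length $r$,
then $k$ unit intervals, then an interval of length $r'$. Expand the $k$
middle factors $1+\chi$, and sort by the first and last places where $1$
is selected:
\[
 \bar m(r+k+r')=\sum_{\ell+\ell'<k}d^-_\ell(r)\,U(k-1-\ell-\ell',0)\,
 d^+_{\ell'}(r')+O((C\beta)^k).
\]
Here $d_0^\pm=1+O(\beta)$ and $|d^\pm_\ell|\le C(C\beta)^\ell$. By
Lemma~\ref{lem:free}, the right-hand side is
$d^-(r)d^+(r')+O((\frac45)^k)$, with $d^\pm=1+O(\beta)$. Therefore
$\bar m(t)=d(t)+O((\frac45)^t)$, where $d$ is $1$-periodic and satisfies
$d(r+r')d(0)=d(r)d(r')$. A bounded homomorphism from $\R$ to $(0,\infty)$
is constant, so $d$ is constant.
\end{proof}

\section{The two-path problem}\label{sec:two}

Fix $n\ge2$ and a pair $\alpha$. The operators $W^0$ and $D_\alpha$
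commute with translations of the variable $y$ of Section~\ref{sub:shf}.
After Fourier transformation in $y$, they act for each $\eta$ on
$L^2(\R^2,\mathrm dr)$. We work on these fibers, and write
$\widetilde D(z,\eta)$ for the fiber of $\widetilde D_\alpha$. Nonreal
$\beta$ is allowed only when $\eta=0$. Our goal is to control
\[
 T=(1-\widetilde D\,wG^0w)^{-1}\widetilde D,
\]
which sums all consecutive interactions of the pair.

\subsection{Reduction to a scalar}

Define $e_a$ by $\frac12\sum_i\xi_i\cdot a\xi_i=q\cdot aq+e_a(\eta)$. For
$|z|\le1$, put
\[
 \delta=|1-z|+|\eta|^2,\quad \sigma=1-z+e_a(\eta),\quad
 A=\frac\mu{4\pi\sqrt{\det a}},\quad \Lambda=A\log\Bigl(1+\frac1\sigma\Bigr).
\]
Since $\operatorname{Re}\sigma\ge0$ and $c\delta\le|\sigma|\le C\delta$,
\begin{equation}\label{eq:L}
 \Lambda=A\log(1+1/\delta)+O(1).
\end{equation}
We write $|f\rangle\langle g|$ for the operator $u\mapsto f\ip gu$.

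\begin{lemma}\label{lem:Gamma}
The operator $\Gamma(z,\eta)=wG^0w-\Lambda|w\rangle\langle w|$ is
uniformly bounded. It extends to $(z,\eta)=(1,0)$, and
$\|\Gamma(z,\eta)-\Gamma(1,0)\|\le C\delta^{1/6}$.
\end{lemma}

\begin{proof}
By \eqref{eq:G0}, we may assume $\delta\le1$. The symbol $W^0$ is
Lipschitz in $(z,\xi)$ by Lemma~\ref{lem:kernels}. Hence
\begin{equation}\label{eq:Lip}
 |G^0(z,q,\eta)-G^0(1,q,0)|\le C\delta^{1/2}(|q|\wedge1)^{-4}.
\end{equation}
Together with \eqref{eq:G0}, this settles the part $|q|>1$ of the
multiplier $G^0$.

For $a_\phi=u_\phi\cdot au_\phi$ with $u_\phi=(\cos\phi,\sin\phi)$, the
angular average of $1/a_\phi$ is $(\det a)^{-1/2}$. Polar coordinates
therefore give
\[
 \int_{|q|\le1}\frac\mu{\sigma+q\cdot aq}\,\frac{\mathrm dq}{(2\pi)^2}-\Lambda
 =\frac\mu{8\pi^2}\int_0^{2\pi}\frac1{a_\phi}
 \log\frac{\sigma+a_\phi}{\sigma+1}\dd\phi ,
\]
which is bounded and Lipschitz in $\sigma$. What remains of $\Gamma$ has
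the kernel
\[
 w(r)w(r')\int_{|q|\le1}\Bigl(e^{iq\cdot(r-r')}G^0(z,q,\eta)
 -\frac\mu{\sigma+q\cdot aq}\Bigr)\frac{\mathrm dq}{(2\pi)^2}.
\]
By \eqref{eq:taylor} and \eqref{eq:G0}, the integrand is at most
$C(1+|r-r'|)/|q|$, also at $(1,0)$. By \eqref{eq:Lip}, it differs from its
value at $(1,0)$ by at most $C\delta^{1/2}|q|^{-4}$. Use the first bound
for $|q|\le\delta^{1/6}$ and the second elsewhere. Both claims follow, for
this part in Hilbert-Schmidt norm.
\end{proof}

By Lemma~\ref{lem:kernels} and Schur's test, $\widetilde D(z,\eta)$ has
norm and Lipschitz constant $O(\beta^2)$. We may thus define
\[
 K=(1-\widetilde D\Gamma)^{-1}\widetilde D,\qquad\kappa=\ip w{Kw}.
\]
Let $K_0,\kappa_0$ be their values at $(1,0)$. Then
\begin{equation}\label{eq:K}
 \|K\|\le C|\beta|^2,\qquad\|K-K_0\|\le C|\beta|^2(\delta\wedge1)^{1/6}.
\end{equation}
At $\eta=0$, the function $\kappa$ is analytic in $(\beta,z)$ for $|z|<1$.
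By \eqref{eq:K}, $\kappa_0$ is analytic in $\beta$. When
$\kappa\Lambda\ne1$, the inversion formula for a rank-one perturbation
shows that $T$ exists, and that
\begin{equation}\label{eq:T}
 T=K+\frac\Lambda{1-\kappa\Lambda}\,K|w\rangle\langle w|K,\qquad
 \ip w{Tw}=\frac\kappa{1-\kappa\Lambda}.
\end{equation}

\subsection{The effective coupling}

The numbers $\mu$ and $\kappa_0$ depend on $n$ and on our choice of time
step. Up to order $\beta^4$, their product does not.

\begin{proposition}\label{prop:coupling}
One has $\mu\kappa_0=\beta^2+c_{21}\beta^3+c_*\beta^4+O(\beta^5)$, where
\[
 c_*=\frac{\log2-\gamma}{4\pi}+\frac{\mathfrak e}2+\frac{c_{31}}3+\frac{c_{22}}4 .
\]
Consequently, under \eqref{eq:window},
\begin{equation}\label{eq:critical}
 (\kappa_0A)^{-1}=\log N-\theta+o(1).
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: a generating function.}
Put $u_k(x)=\int\mathsf Z_{0,k}(x,y)\dd y$, and
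\[
 \Phi(k)=m(k,0)^{-2}\int_{\R^2}\bigl(\E[u_k(0)u_k(x)]-m(k,0)^2\bigr)\dd x
 =\sum_{j\ge2}\Phi_j(k)\beta^j .
\]
For small $|z|$, one has $G^\alpha-G^0=\sum_{j\ge1}G^0(D_\alpha G^0)^j$.
Take the fiber $\eta=0$ and integrate the kernels over $r$ and $r'$. All
sums and integrals converge absolutely, by Lemma~\ref{lem:kernels}. Since
$U^0(k+1,0)=e^{-n\lambda(k+1)}m(k,0)^n$, formula \eqref{eq:T} gives
\begin{equation}\label{eq:match}
 \sum_{k\ge0}z^{k+1}U^0(k+1,0)\,\Phi(k)
 =G^0(z,0)^2\,\frac\kappa{1-\kappa\Lambda}.
\end{equation}

\step{Step 2: the first coefficients of $\Phi$.}
Let $X$ and $X'$ be the integrals of $V$ over $[0,k]$ along $B$ and
$x+B'$. Given the paths, let $C_{jl}$ be the joint cumulant of $j$ copies
of $X$ and $l$ copies of $X'$. Let $Y=C_{20}-E[C_{20}]$ and
$Y'=C_{02}-E[C_{02}]$ be the centered self-intersections. As a power
series in $\beta$,
\[
 \Phi(k)=E\int\Bigl(1+\frac{\beta^2}2(Y+Y')+O(\beta^3)\Bigr)
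 \Bigl(\exp\Bigl\{\sum_{j,l\ge1}\frac{\beta^{j+l}}{j!\,l!}C_{jl}\Bigr\}-1\Bigr)\dd x .
\]
Termwise integration is allowed: for fixed $k$ the integrand is analytic
and bounded, and it vanishes when
$|x|>1+\max_{[0,k]}|B|+\max_{[0,k]}|B'|$.

The integral $\int C_{11}\dd x$ does not depend on the paths, so the term
$(Y+Y')C_{11}$ contributes nothing. For $j,l\ge1$, stationarity and (A2)
give $E\int C_{jl}\dd x=c_{jl}k+O(1)$. Therefore
\[
 \Phi_2=k+O(1),\qquad\Phi_3=c_{21}k+O(1),\qquad
 \Phi_4=\tfrac12I_k+\Bigl(\frac{c_{31}}3+\frac{c_{22}}4\Bigr)k+O(1),
\]
where $I_k=E\int C_{11}^2\dd x$.

In $I_k$, let the times on $B$ be $s$ and $s+u$, and let those on $B'$ be
$s+t$ and $s+u+t'$. The spatial arguments of the two factors $R$ differ by
a centered Gaussian vector with covariance $\varrho I$, where
$\varrho=|u|+|u-\tau|$ and $\tau=t-t'$. The admissible values of $s$ have
measure $(k-\varrho/2)_++O(1)$, and there are none when $|u|>k$. Since
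$\iint|R(t,x)R(t',x')|\,p_\varrho(x-x')\dd x\dd x'\le C/(1+\varrho)$, we get
\[
 I_k=\int_{\R^6}R(t,x)R(t',x')\int_\R\Bigl(k-\frac\varrho2\Bigr)_+
 p_\varrho(x-x')\dd u\,\dd t\dd x\dd t'\dd x'+O(\log k).
\]
As a function of $u$, $\varrho$ equals $|\tau|$ on an interval of length
$|\tau|$. Elsewhere it covers $(|\tau|,\infty)$ twice, with slope $\pm2$.
The inner integral thus equals
\[
 k|\tau|\,p_{|\tau|}(x-x')+\int_{|\tau|}^{2k}\Bigl(k-\frac\varrho2\Bigr)
 p_\varrho(x-x')\dd\varrho .
\]
It follows that $I_k/k=\mathfrak e+(\log(2k)-1)/(2\pi)+o(1)$.

\step{Step 3: comparison as $z\uparrow1$.}
Multiply \eqref{eq:match} by $(1-z)^2/\mu$, and take the coefficients of
$\beta^2$, $\beta^3$ and $\beta^4$. On both sides they are analytic in
$|z|<1$, so they agree for all $z\in(0,1)$.

On the left, the Taylor coefficients of $U^0(k+1,0)/\mu-1$ are
exponentially small in $k$, by Lemma~\ref{lem:free} and Cauchy's estimate.
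Also, since $\int_0^\infty te^{-t}\log t\dd t=1-\gamma$,
\[
 (1-z)^2\sum_{k\ge1}z^{k+1}k\log k=\log\frac1{1-z}+1-\gamma+o(1).
\]
Up to $o(1)$, the three coefficients on the left are therefore
\[
 1,\qquad c_{21},\qquad c_*+\frac1{4\pi}\log\frac1{1-z}.
\]
On the right, write $\mu\kappa_0=\sum_{j\ge2}g_j\beta^j$. Uniformly in
complex $\beta$, one has $(1-z)G^0(z,0)=\mu+O(1-z)$ and
$\kappa=\kappa_0+O((1-z)^{1/6})$. Only $\kappa+\kappa^2\Lambda$
contributes up to order $\beta^4$. Up to $o(1)$, the coefficients are thus
\[
 g_2,\qquad g_3,\qquad g_4+\frac{g_2^2}{4\pi}\log\frac1{1-z}.
\]
This proves the expansion. With \eqref{eq:det}, it yields
\[
 \frac1{\kappa_0A}=\frac{4\pi\sqrt{\det a}}{\mu\kappa_0}
 =\frac{4\pi}{\beta^2}-\frac{4\pi c_{21}}\beta
 +4\pi\Bigl(c_{21}^2-c_*+\frac{\mathfrak d}2\Bigr)+O(\beta).
\]
The constant term is $-\theta_V$, and \eqref{eq:critical} follows.
\end{proof}

\subsection{The pair interaction in the critical window}

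From now on $\beta=\beta_N$ is as in Theorem~\ref{thm:main}, and $N$ is
large. The quantities $\beta^2$, $\kappa_0$ and $1/\log N$ are then
comparable. The functions $\varphi=K_0w/\kappa_0$ and
$\varphi'=K_0^{\mathsf T}w/\kappa_0$ are bounded in $L^2$, uniformly in
$N$, and satisfy $\ip w\varphi=\ip w{\varphi'}=1$.

\begin{proposition}\label{prop:T}
There is $C_0$ such that, for $|z|\le1$ and $N(\delta\wedge1)\ge C_0$, the
operator $T$ exists and
\begin{equation}\label{eq:Tbound}
 \|T(z,\eta)\|\le C/\log\bigl(N(\delta\wedge1)\bigr).
\end{equation}
For every fixed $\zeta$ with sufficiently large real part,
\begin{equation}\label{eq:Tlimit}
 \sup_\eta\bigl\|T(e^{-\zeta/N},\eta/\sqrt N)
 -J(\zeta,\eta)\,|\varphi\rangle\langle\varphi'|\bigr\|\longrightarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:L} and \eqref{eq:K}, $(\kappa-\kappa_0)\Lambda=O(\beta^2)$.
With \eqref{eq:critical}, this gives
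\[
 1-\kappa\Lambda=\kappa_0A\bigl[\log(N(\delta\wedge1))+O(1)\bigr].
\]
Since $|\Lambda|\le C\log N$, \eqref{eq:T} proves \eqref{eq:Tbound}.

Now evaluate at $(e^{-\zeta/N},\eta/\sqrt N)$, with $\eta$ in a bounded
set. Uniformly on this set, $N\sigma\to\zeta+e(\eta)$,
$K=K_0+o(\beta^2)$ and $(\kappa-\kappa_0)\Lambda=o(\beta^2)$. Hence
$\kappa_0\Lambda\to1$ and
\[
 1-\kappa\Lambda=\kappa_0A\bigl[\log(\zeta+e(\eta))-\theta+o(1)\bigr].
\]
As $A\to1/(4\pi)$, \eqref{eq:T} gives \eqref{eq:Tlimit} on bounded sets.
For large $|\eta|$, both terms in \eqref{eq:Tlimit} are small, by
\eqref{eq:Tbound} and the definition of $J$.
\end{proof}

\section{Convergence of the moment operators}\label{sec:n}

Let $\mathcal D$ be the unitary dilation
$\mathcal Df(x)=N^{-j/2}f(x/\sqrt N)$ of $L^2(\R^{2j})$, for any $j$. Then
$M_n^N(t)=\mathcal D^*M(Nt)\mathcal D$.

When $n=1$, \eqref{eq:MU} and \eqref{eq:m} show that the symbol of
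$M_1^N(t)$ is bounded and tends pointwise to $e^{-t|\xi|^2/2}$, uniformly
in $t\le T$. Therefore
\begin{equation}\label{eq:mean}
 M_1^N(t)\longrightarrow Q_1(t)\quad\text{strongly, uniformly in }t\in[0,T].
\end{equation}
In the rest of this section, $n\ge2$.

\subsection{Propagation between interactions}

For a pair $\alpha$, write $\eta_\alpha=\eta_\alpha(\xi)$ for the
corresponding variable $\eta$. For $u,u'\in L^2(\R^{2n-2})$,
$f\in L^2(\R^{2n})$, $\epsilon>0$ and $\alpha\ne\alpha'$,
\begin{equation}\label{eq:DFT}
 \int\frac{|u(\eta_\alpha)f(\xi)|}{\epsilon+|\xi|^2}\dd\xi
 \le\frac C{\sqrt\epsilon}\|u\|\|f\|,\qquad
 \int\frac{|u(\eta_\alpha)u'(\eta_{\alpha'})|}{|\xi|^2}\dd\xi
 \le C\|u\|\|u'\|.
\end{equation}
The first bound is the Cauchy-Schwarz inequality. The second goes back to
\cite[Lemma~3.1]{DFT}, and we recall the argument. The kernels of
$\eta_\alpha$ and $\eta_{\alpha'}$ are planes that meet only at $0$.
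Choose linear coordinates $k,k'\in\R^2$ along these planes, and $k''$
along a complement. Then $u(\eta_\alpha)$ is a function of $(k',k'')$,
$u'(\eta_{\alpha'})$ is a function of $(k,k'')$, and
$|\xi|^2\ge c(|k|^2+|k'|^2)$. The kernel $(|k|^2+|k'|^2)^{-1}$ is bounded
on $L^2(\R^2)$, by Schur's test with the function $1/|k|$.

\begin{lemma}\label{lem:legs}
For $|z|<1$, one has $\|G^0\|\le C|1-z|^{-1}$ and
\[
 \|w_\iota G^0\|+\|G^0w_\iota\|\le C|1-z|^{-1/2}.
\]
Moreover, $\|w_\iota G^0w_{\iota'}\|\le C$, unless $\iota$ and $\iota'$
are the same pair.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:G0}. For the others, write
$G^0=1+(G^0-1)$. The identity contributes a bounded term. Let $S^r_\alpha$
be the restriction to $\{x_\alpha=r\}$. In Fourier variables it differs
from $S_\alpha$ by the factor $e^{iq\cdot r}$. By \eqref{eq:G0} and
\eqref{eq:DFT}, uniformly in $r,r'$,
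\[
 \|S_\alpha^r(G^0-1)\|\le C|1-z|^{-1/2},\qquad
 \|S_\alpha^r(G^0-1)(S_{\alpha'}^{r'})^*\|\le C\quad(\alpha\ne\alpha').
\]
Since $w\in L^2(\R^2)$, this proves the lemma for pairs. Each term of
$w_*$ is a product of two different pair weights, both bounded by one. We
may keep either of them, and in particular one that differs from the pair
kept on the other side of $G^0$. This covers the index $*$.
\end{proof}

\subsection{The generating function}

\begin{proposition}\label{prop:resolvent}
There is $\zeta_0>0$ such that, for large $N$ and $|z|\le e^{-\zeta_0/N}$,
the operator $1-W(z)$ is invertible and $\|G(z)\|\le C/|1-z|$. For
$\operatorname{Re}\zeta\ge\zeta_0$,
\[
 N^{-1}\mathcal D^*G(e^{-\zeta/N})\mathcal D\longrightarrow\cR(\zeta)
 \quad\text{strongly}.
\]
\end{proposition}

\begin{proof}
\textit{Step 1: the series.}
Put $T_\iota=(1-\widetilde D_\iota w_\iota G^0w_\iota)^{-1}\widetilde D_\iota$.
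Lemmas~\ref{lem:kernels} and~\ref{lem:legs} give $\|T_*\|\le C\beta^2$. On
our disc $N|1-z|\ge\zeta_0/2$, so \eqref{eq:Tbound} gives
$\|T_\alpha\|\le C/\log\zeta_0$ for large $\zeta_0$.

For small $|z|$, expand $(1-W^0-\sum_\iota D_\iota)^{-1}$ around $G^0$,
and group consecutive equal indices:
\begin{equation}\label{eq:series}
 G=G^0+\sum_{k\ge1}\ \sum_{\iota_1\ne\cdots\ne\iota_k}
 (G^0w_{\iota_1})T_{\iota_1}(w_{\iota_1}G^0w_{\iota_2})T_{\iota_2}\cdots
 T_{\iota_k}(w_{\iota_k}G^0).
\end{equation}
Fix $\zeta_0$ large. By Lemma~\ref{lem:legs}, the terms of order $k$ then
have total norm at most $C2^{-k}/|1-z|$ on the whole disc. By analytic
continuation, the series is the inverse of $1-W(z)$ there. This proves the
first claim. It also allows us to take limits term by term.

\step{Step 2: the limit of each term.}
Let $z=e^{-\zeta/N}$, and conjugate $N^{-1}$ times \eqref{eq:series} by
$\mathcal D$. Terms containing $T_*$ tend to zero in norm. In the others,
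\eqref{eq:Tlimit} allows us to replace each $w_\alpha T_\alpha w_\alpha$,
with an error $o(1)$ in norm, by
\[
 P_\alpha\,\mathcal DJ\mathcal D^*\,P'_\alpha,\qquad
 P_\alpha=\int w(r)\varphi(r)(S_\alpha^r)^*\dd r,\quad
 P'_\alpha=\int w(r)\varphi'(r)S_\alpha^r\dd r .
\]
It remains to prove the strong convergences
\begin{equation}\label{eq:four}
\begin{aligned}
 N^{-1}\mathcal D^*G^0\mathcal D&\to\cR_0,&
 N^{-1/2}\mathcal D^*G^0P_\alpha\mathcal D&\to\cR_0S_\alpha^*,\\
 N^{-1/2}\mathcal D^*P'_\alpha G^0\mathcal D&\to S_\alpha\cR_0,&
 \mathcal D^*P'_\alpha G^0P_{\alpha'}\mathcal D&\to S_\alpha\cR_0S_{\alpha'}^*
 \quad(\alpha\ne\alpha').
\end{aligned}
\end{equation}

First replace $G^0$ by $G^0-1$. By Lemma~\ref{lem:free}, the symbol
$N^{-1}(G^0-1)(z,\xi/\sqrt N)$ is at most $C/(1+|\xi|^2)$, and tends to
$(\zeta+\frac12|\xi|^2)^{-1}$. Since
$S^r_\alpha\mathcal D=N^{-1/2}\mathcal DS_\alpha^{r/\sqrt N}$, the
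operator $N^{1/2}\mathcal D^*P'_\alpha\mathcal D$ is $S_\alpha$ composed
with the multiplier
\[
 \int w(r)\varphi'(r)e^{iq\cdot r/\sqrt N}\dd r
 =1+O\bigl(1\wedge(|q|/\sqrt N)\bigr).
\]
The analogous statement holds for $P_\alpha$. Thus the Fourier kernels in
\eqref{eq:four} converge pointwise. They are dominated by the kernels in
\eqref{eq:DFT}, with $\epsilon=1$. Dominated convergence, first in the
integration variable and then in $L^2$, gives the stated limits.

Next replace $G^0$ by $1$. The first three operators in \eqref{eq:four}
then have norm $O(N^{-1/2})$, and the fourth is bounded. Let
$u\in C_c(\R^{2n-2})$, and let $(r,y)$ be the coordinates attached to
$\alpha'$. For fixed $r$, the map $y\mapsto x_\alpha$ is affine and onto
$\R^2$. Hence
\[
 \|P'_\alpha P_{\alpha'}\mathcal Du\|^2
 \le C\int w(x_\alpha)^2|\varphi(r)|^2|\mathcal Du(y)|^2\dd r\dd y\le C_u/N .
\]
So the fourth operator tends strongly to zero. This proves
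\eqref{eq:four}, and the limit of \eqref{eq:series} is \eqref{eq:GQT}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moments}}

We have $G'=GW'G$, and $W'(z)=\Pi+O(\beta^2)$ for $|z|\le1$ by
Lemma~\ref{lem:kernels}. Thus $\|G'(z)\|\le C|1-z|^{-2}$ on the disc of
Proposition~\ref{prop:resolvent}. For $k\ge1$ and any circle
$z=\varrho e^{i\phi}$ in this disc,
\[
 kU(k)=\frac1{2\pi}\int_{-\pi}^\pi z^{1-k}G'(z)\dd\phi .
\]
Take $\varrho=e^{-\zeta_0/(k\wedge N)}$. Since
$\int|1-z|^{-2}\dd\phi=2\pi/(1-\varrho^2)\le Ck$, we obtain
$\|U(k)\|\le Ce^{\zeta_0k/N}$. With \eqref{eq:MU}, this proves
\eqref{eq:unif}.

Now let $k=\lfloor Nt_N\rfloor$ and $z=e^{-\zeta/N}$, with
$\zeta=\zeta_0+i\omega$. Then
\[
 \frac kN\,\mathcal D^*U(k)\mathcal D=\frac1{2\pi}\int_{-\pi N}^{\pi N}
 e^{\zeta(k-1)/N}\,N^{-2}\mathcal D^*G'(z)\mathcal D\dd\omega .
\]
The integrand has norm at most $C|\zeta|^{-2}$. Since
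$\mathcal D^*W'(z)\mathcal D\to1$ strongly, it converges strongly to
$e^{\zeta t}\cR(\zeta)^2$. By dominated convergence and the spectral
theorem, the right-hand side converges strongly to $te^{-tH_n^\theta}$.
Finally, $\mathcal D^*\Pi_r\mathcal D\to1$ strongly, uniformly in
$r\in[0,1]$. Hence \eqref{eq:MU} gives $M_n^N(t_N)\to Q_n(t)$. \qed

\section{Increment estimates}\label{sec:incr}

Fix $f,g\in C_c^\infty(\R^2)$, $T>0$ and an even integer $n$. Constants
may depend on these data. Write $\Pi^N=\mathcal D^*\Pi\mathcal D$. In this
section, the critical tuning is used only through \eqref{eq:unif}.

\begin{lemma}[Short time intervals]\label{lem:short}
Let $N^{-1/2}\le h\le1$ and $0\le r\le3h$. Let $\nu$ be a random function
on $\R^2$, independent of the potential after time $Ns$, such that
$\|\E[|\nu|^{\otimes k}]\|\le1$ for $1\le k\le2n$. Then
\[
 \bigl\|\ip\nu{Z^N_{s,s+r}\,g-\bar m(Nr)g}\bigr\|_n\le Ch^{1/8}.
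\]
\end{lemma}

\begin{proof}
Put $\varrho=h^{1/4}$. Let $Z'$ be the contribution to $Z^N_{s,s+r}$ of
the paths that stay within distance $\varrho$ of their starting point, in
the rescaled moving frame. Split the variable into
\[
 \Xi_1=\ip\nu{(Z^N_{s,s+r}-Z')g},\quad
 \Xi_2=\ip\nu{(\E Z'-\bar m(Nr))g},\quad
 \Xi_3=\ip\nu{(Z'-\E Z')g}.
\]
By Lemma~\ref{lem:annealed}, $\E[Z^N_{s,s+r}-Z']$ is the convolution with
a positive measure of mass at most $C_ph^{p/4}$, for every $p$. Thus
$\|\Xi_1\|_1\le C_ph^{p/4}$, while $\|\Xi_1\|_{2n}\le C$ by
\eqref{eq:unif}. Interpolation gives $\|\Xi_1\|_n\le Ch$. The same mass
bound and the smoothness of $g$ give
$\|\Xi_2\|_n\le\|(\E Z'-\bar m(Nr))g\|\le C\varrho$.

Finally, $\E[\Xi_3^n]\le\|F\|$, where
$F(x)=\E\prod_{i=1}^n(Z'g-\E Z'g)(x_i)$. Let $\mathcal A_b$ be the set of
$x\in\R^{2n}$ such that every $x_i$ is within distance $b$ of another
component. If $x\notin\mathcal A_{5\varrho}$, one centered factor is
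independent of the others by (A2), so $F(x)=0$. A path counted by $Z'$
moves by at most $\varrho$. Expanding the product therefore gives
\[
 |F|\le\sum_{S\subset\{1,\dots,n\}}
 \bigl(M^N_{|S|}(r)\otimes M_1^N(r)^{\otimes(n-|S|)}\bigr)
 \bigl(\mathbf 1_{\mathcal A_{7\varrho}}|g|^{\otimes n}\bigr),
\]
where the first operator acts on the components in $S$. A graph on $n$
vertices without isolated vertices has a spanning forest with at least
$n/2$ edges. Hence $\mathcal A_{7\varrho}\cap(\operatorname{supp}g)^n$ has
measure at most $C\varrho^n$. By \eqref{eq:unif},
$\|F\|\le C\varrho^{n/2}$, so that $\|\Xi_3\|_n\le Ch^{1/8}$.
\end{proof}

\begin{proposition}[Uniform increment bounds]\label{prop:incr}
Put $\Xi^N_{s,t}=\ip f{(Z^N_{s,t}-\E Z^N_{s,t})g}$. For large $N$, and for
$s\le t$ and $s'\le t'$ in $[-T,T]$,
\[
 \|\Xi^N_{s',t'}-\Xi^N_{s,t}\|_n\le C(|s-s'|+|t-t'|)^{1/32}.
\]
\end{proposition}

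\begin{proof}
The field $V(-t,x)$ satisfies (A1)-(A3), and its moment operators are the
transposes of ours. It therefore satisfies \eqref{eq:unif}. By time
reversal, it is enough to treat $s=s'$ and $0<t'-t\le1$.

\step{Step 1: $t'-t\le N^{-2}$.}
By Lemma~\ref{lem:cut}, \eqref{eq:basic} and \eqref{eq:unif}, removing the
potential on $[Nt,Nt']$ changes $\ip f{Z^N_{s,t'}g}$ by at most $CN(t'-t)$
in $L^n$. Also,
$\|\mathcal D^*\Pi_{N(t'-t)}\mathcal Dg-g\|\le CN(t'-t)$. The increment is
thus at most $C(t'-t)^{1/2}$.

\step{Step 2: $t'-t>N^{-2}$.}
Put $h=(t'-t)^{1/4}\ge N^{-1/2}$. If $t-s\le2h$, apply
Lemma~\ref{lem:short} with $\nu$ a multiple of $f$. It bounds both
$\|\Xi^N_{s,t}\|_n$ and $\|\Xi^N_{s,t'}\|_n$ by $Ch^{1/8}$.

Otherwise, put $L=\lfloor\sqrt N\rfloor$, $t_\ell=t-2h+\ell/N$ and
\[
 \mathcal Y_\ell=Z^N_{s,t_0}(Z^N_{t_0,t_1}-\Pi^N)\cdots
 (Z^N_{t_{\ell-1},t_\ell}-\Pi^N).
\]
For $u\in\{t,t'\}$, identity \eqref{eq:first} reads
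\[
 \ip f{Z^N_{s,u}g}=\sum_{\ell<L}\ip{\nu_\ell}{Z^N_{t_{\ell+1},u}\,g}
 +\ip f{\mathcal Y_LZ^N_{t_L,u}\,g},\qquad
 \nu_\ell=(\mathcal Y_\ell\Pi^N)^{\mathsf T}f .
\]
Apply Lemma~\ref{lem:cut} to $k\le2n$ paths. Take for $\Theta$ the product
of their $k\ell$ one-path factors $\chi$, so that
$\|\Theta\|_2\le(C\beta)^{k\ell}$. With \eqref{eq:unif}, this gives
$\|\E[|\nu_\ell|^{\otimes k}]\|\le(C2^{-\ell})^k$. In the same way, the
last term is at most $C2^{-L}\le Ch$ in $L^n$.

The function $\nu_\ell$ is independent of the potential after time
$Nt_{\ell+1}$, and $u-t_{\ell+1}\in[h,3h]$. Lemmas~\ref{lem:short}
and~\ref{lem:annealed}, with $Nh\ge\sqrt N$, give
\[
 \bigl\|\ip{\nu_\ell}{Z^N_{t_{\ell+1},u}\,g}
 -\bar m_\infty\ip{\nu_\ell}g\bigr\|_n\le C2^{-\ell}h^{1/8}.
\]
The term $\bar m_\infty\ip{\nu_\ell}g$ is the same for $u=t$ and $u=t'$.
Subtracting, summing over $\ell$ and centering, we obtain the bound
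$Ch^{1/8}=C(t'-t)^{1/32}$.
\end{proof}

\section{Conclusion: proof of Theorem~\ref{thm:main}}\label{sec:end}

\step{Tightness.}
Take $n>64$ in Proposition~\ref{prop:incr}. Since $\Xi^N_{t,t}=0$, the
Kolmogorov-Chentsov criterion shows that $(\Xi^N)$ is tight for locally
uniform convergence. By \eqref{eq:mean}, so is
$(s,t)\mapsto\ip f{Z^N_{s,t}g}$. Countably many functions $f\otimes g$
suffice to define the vague topology and to bound the masses of compact
sets. Hence $(Z^N)$ is tight in $\mathcal C$. We pass to a subsequence
with limit $\cZ$, and check the conditions of Theorem~\ref{thm:Tsai}.

\step{Moments.}
For $f_i,g_i\in C_c(\R^2)$, the products
$\prod_{i\le n}\ip{f_i}{Z^N_{s,t}g_i}$ are bounded in $L^2(\Omega)$, by
\eqref{eq:unif} at order $2n$. Stationarity and Theorem~\ref{thm:moments}
give $\E[\cZ_{s,t}^{\otimes n}]=Q_n(t-s)$.

\step{Independence.}
For $s<t$ and large $N$, put $\widehat Z^N_{s,t}=Z^N_{s,t-1/N}\Pi^N$.
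Apply Lemma~\ref{lem:cut} to two paths, with $\Theta$ the product of their
one-path factors $\chi$ on $[Nt-1,Nt]$. With \eqref{eq:unif}, this gives,
for $s<t\le u$,
\begin{equation}\label{eq:gap}
 \bigl\|\ip f{(Z^N_{s,u}-\widehat Z^N_{s,t}Z^N_{t,u})g}\bigr\|_2
 \le C\beta\|f\|\|g\|\longrightarrow0 .
\end{equation}
Taking $u=t$ shows that $Z^N_{s,t}$ may be replaced by
$\widehat Z^N_{s,t}$ in any joint limit. For $t_0<\dots<t_k$, the kernels
$\widehat Z^N_{t_{j-1},t_j}$ are independent by (A2). Their limits are
therefore independent.

\step{Composition.}
Let $s<t<u$, and let $f,g\in C_c(\R^2)$ be nonnegative. Let $\mathsf K$ be
an operator with a nonnegative kernel in $C_c(\R^4)$. By independence,
\[
 \bigl\|\ip f{\widehat Z^N_{s,t}(1-\mathsf K)Z^N_{t,u}g}\bigr\|_2^2
 =\bigl\langle f^{\otimes2},M_2^N(t-s-\tfrac1N)\,\Pi^N
 (1-\mathsf K)^{\otimes2}M_2^N(u-t)g^{\otimes2}\bigr\rangle .
\]
The map $(\mathsf m,\mathsf m')\mapsto\ip f{\mathsf m\mathsf K\mathsf m'g}$
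is vaguely continuous on pairs of measures. By \eqref{eq:gap},
Theorem~\ref{thm:moments} and Fatou's lemma,
\begin{equation}\label{eq:CK}
 \bigl\|\ip f{(\cZ_{s,u}-\cZ_{s,t}\mathsf K\cZ_{t,u})g}\bigr\|_2^2
 \le\bigl\langle f^{\otimes2},Q_2(t-s)(1-\mathsf K)^{\otimes2}
 Q_2(u-t)g^{\otimes2}\bigr\rangle .
\end{equation}
Let $\rho_\ell\in C_c(\R^2)$ be a nonnegative approximation of the
identity. The kernel $\rho_\ell(y-y')$ is an increasing limit of kernels
in $C_c(\R^4)$, and the corresponding operators converge strongly. By
monotone convergence and Fatou's lemma, \eqref{eq:CK} therefore holds when
$\mathsf K$ is the convolution with $\rho_\ell$. In particular, the
composed measure is almost surely locally finite. As $\ell\to\infty$, the
right-hand side of \eqref{eq:CK} tends to zero. This gives the required
vague convergence in probability.

By Theorem~\ref{thm:Tsai}, every subsequential limit has the law
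$\mathrm{SHF}(\theta)$. \qed

\begin{thebibliography}{99}
\bibitem{BC} L. Bertini and N. Cancrini, The two-dimensional stochastic
heat equation: renormalizing a multiplicative noise, \emph{J. Phys. A} 31
(1998).
\bibitem{CSZ17} F. Caravenna, R. Sun and N. Zygouras, Universality in
marginally relevant disordered systems, \emph{Ann. Appl. Probab.} 27
(2017).
\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras, The critical 2d
stochastic heat flow, \emph{Invent. Math.} 233 (2023).
\bibitem{DFT} G. Dell'Antonio, R. Figari and A. Teta, Hamiltonians for
systems of $N$ particles interacting through point interactions,
\emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 60 (1994).
\bibitem{Deya} A. Deya, Construction and discrete approximation of the
renormalized fractional parabolic Anderson model, arXiv:2611.18812.
\bibitem{DR} J. Dimock and S. G. Rajeev, Multi-particle Schr\"odinger
operators with point interactions in the plane, \emph{J. Phys. A} 37
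(2004).
\bibitem{DHP} H. Drillick, J. Hou and S. Parekh, A universality result for
the critical 2d stochastic heat flow, arXiv:2609.15832.
\bibitem{GQT} Y. Gu, J. Quastel and L.-C. Tsai, Moments of the 2D SHE at
criticality, \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{GRZ} Y. Gu, L. Ryzhik and O. Zeitouni, The Edwards-Wilkinson
limit of the random heat equation in dimensions three and higher,
\emph{Comm. Math. Phys.} 363 (2018).
\bibitem{GT} Y. Gu and L.-C. Tsai, Another look into the Wong-Zakai
theorem for stochastic heat equation, \emph{Ann. Appl. Probab.} 29 (2019).
\bibitem{HP} M. Hairer and \'E. Pardoux, A Wong-Zakai theorem for
stochastic PDEs, \emph{J. Math. Soc. Japan} 67 (2015).
\bibitem{HS} M. Hairer and H. Shen, A central limit theorem for the KPZ
equation, \emph{Ann. Probab.} 45 (2017).
\bibitem{Hei} L. Heinrich, A method for the derivation of limit theorems
for sums of $m$-dependent random variables, \emph{Z. Wahrsch. Verw.
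Gebiete} 60 (1982).
\bibitem{Kot} S. Kotitsas, The heat equation with time-correlated random
potential in $d=2$: Edwards-Wilkinson fluctuations, arXiv:2405.01519.
\bibitem{NZ} B. Nagy and J. Zem\'anek, A resolvent condition implying
power boundedness, \emph{Studia Math.} 134 (1999).
\bibitem{Sur} S. Surendranath, Continuous-time directed polymers to the
critical SHF via moments, arXiv:2608.11603.
\bibitem{Tsai} L.-C. Tsai, Stochastic heat flow by moments,
arXiv:2410.14657.
\end{thebibliography}

\end{document}
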